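\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\ran}{ran}

\begin{document}
\title[Sampling without aliasing in hyperbolic space]{Sampling without aliasing in hyperbolic space and Perelomov's problem for the continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Because of aliasing, a Euclidean lattice fails to determine the functions with certain spectra of arbitrarily small measure. We prove that this never happens in hyperbolic space. Let $\Lambda\subset\HH^n$, $n\geq2$, be a finite union of orbits of an arbitrary lattice, and let $S$ be an arbitrary Borel set of frequencies of finite Plancherel measure. Then $\Lambda$ is a uniqueness set for the functions with spectrum in $S$ if and only if the measure of $S$ is at most the density of $\Lambda$. Dually, $\Lambda$ carries a non-zero measure with square-summable masses and a spectral gap on $S$ if and only if the measure of $S$ is less than the density. This answers Perelomov's completeness question for the coherent states attached to the continuous spectrum of the Laplacian, the critical case included. Von Neumann dimension gives the necessary conditions. We show that they are sufficient by comparing two estimates for the flux through a hyperplane.
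\end{abstract}
\maketitle

\section{Introduction}

In hyperbolic space a fixed proportion of the volume of a large ball lies next to its boundary, and the counting arguments of Euclidean sampling theory break down. Sharp results have nevertheless been proved for holomorphic functions, whose zeros can be counted and divided out. Band-limited functions have no such structure. For them we know of no earlier sufficient condition for uniqueness which reaches the critical density.

In this paper we determine exactly when a periodic set in hyperbolic space is a uniqueness set for band-limited functions. The answer is simpler than in Euclidean space: it depends only on the density of the set and the measure of the spectrum.

\subsection{The Nyquist rate and aliasing}

Landau \cite{Landau} proved that stable sampling of functions on $\R^n$ with a given spectrum requires a density at least equal to the measure of the spectrum. For a lattice this is far from sufficient, even for uniqueness. The translates of the spectrum by the dual lattice must be essentially disjoint \cite{PM}, and otherwise distinct frequencies become indistinguishable. This is \emph{aliasing}. It occurs for spectra of arbitrarily small measure, and for $n\geq2$ it prevents every lattice from attaining Landau's bound for a ball. Sets which serve for all spectra of subcritical measure must therefore be aperiodic. They were constructed for compact spectra by Olevskii and Ulanovskii \cite{OU} and by Matei and Meyer \cite{MM}. Uniqueness sets for all measurable spectra on the line have recently been obtained by Bertolini, Florit-Simon, Liehr and Taylor \cite{BFLT}.

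On hyperbolic spaces and other symmetric spaces, sufficiently dense sets are known to be sampling sets for band-limited functions \cite{FP,Pes,CO}. The constants in these results do not identify a critical density.

\subsection{The completeness problem}

In 1972 Perelomov \cite{Per72} asked whether the completeness of the coherent states labelled by a discrete subgroup is decided by the volume of a fundamental domain. For reproducing kernels, completeness means that the orbit is a uniqueness set. In the Bergman spaces of the disc the answer is positive, by work of Perelomov \cite{Per73}, Seip \cite{Seip} and Jones \cite{Jones}. Abreu and Speckbacher \cite{AS} proved the necessary volume conditions in a family of non-analytic spaces containing the eigenspaces of the Maass operator. Their critical density is the normalized trace of a localization operator, as Seip had predicted. Necessary conditions of this kind hold very generally \cite{Bekka04,RV,ER}, and so does the existence of \emph{some} complete orbit of a discrete series representation at admissible covolume. What is missing, as pointed out in \cite{AS}, is a sufficient condition for a \emph{given} vector. The conditions of Jones and Seip depend on holomorphy; see the discussion in \cite{Abreu}.

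We solve this problem for the continuous spectrum of the Laplacian, for every lattice and in every dimension. A qualitative precursor is the theorem of Cowling and Steger \cite{CS}, by which spherical principal series remain irreducible and pairwise inequivalent on a lattice. It says that two single frequencies are not aliases of each other. It gives no information on sets of frequencies of positive measure.

\subsection{von Neumann dimension and general position}

Let $\cM$ be the space of functions with spectrum in $S$ which vanish on a periodic set $\Lambda$. Let $\cN$ be the space of measures on $\Lambda$ with square-summable masses whose spectrum avoids $S$. The trace computation of \cite{Atiyah,Jones,AS} gives the difference $\dim\cM-\dim\cN$ of their von Neumann dimensions. Our task is to show that one of the two spaces is zero.

If $f\in\cM$ and $g\in\cN$, then $f\overline g=0$, so the integral of $f\overline g$ over every half-space vanishes. By Green's formula this integral is a flux through the bounding hyperplane, and it is given by a Cauchy kernel in the spectral variable. On the modes of frequency at most $M$ along the hyperplane, this bilinear form has at least a constant times $M^n$ singular values larger than $e^{-cM}$, per unit area. On the other hand, we prove that a non-zero invariant subspace, however small its dimension, fills these modes up to a defect $O(M^{n-1/2})$. For large $M$ the form cannot vanish on $\cM\times\cN$.

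Several ideas have antecedents elsewhere. Cutting along a wall in order to constrain a von Neumann dimension is in the spirit of Linnell's argument for free groups \cite{Linnell}, and of the way kernel and cokernel are paired by Mai, Speicher and Yin \cite{MSY}. Lemma~\ref{lem:balance} is a one-sided analogue of the scaling theorems of Barthe and Forster \cite{Barthe,Forster}, and it uses shorted operators \cite{AT}. Lemma~\ref{lem:mixing} is a relative of the Hilbert--Schmidt estimates used in quantum ergodicity by Le Masson and Sahlsten \cite{LS}.

\subsection{Outline}

Section~2 contains the statements. Section~3 collects the facts we need from harmonic analysis and von Neumann algebras, and the proofs are in Section~4.

\section{Results}

Let $\HH=\HH^n$, $n\geq2$, be real hyperbolic space of curvature $-1$. The group $G=SO_0(n,1)$ acts on $L^2(\HH)$ by $\pi(g)f=f\circ g^{-1}$. For $n=2$ it is $PSL(2,\R)$. We write the spectrum of the positive Laplacian $\Delta$ as
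\[
\lambda_t=\rho^2+t^2,\qquad t\geq0,\qquad \rho=\frac{n-1}{2}.
\]
For a Borel set $S\subset[0,\infty)$, let $P_S$ be the spectral projection for $\{\lambda_t:t\in S\}$ and let $PW_S$ be its range. The \emph{Plancherel measure} $\nu$ is normalized so that, when $\nu(S)<\infty$, the space $PW_S$ has a reproducing kernel with $k_S(z,z)=\nu(S)$. For $n=2$ one has $d\nu=\frac1{2\pi}t\tanh(\pi t)\,dt$.

Let $\Gamma\subset G$ be a lattice, that is, a discrete subgroup with a fundamental domain $\Omega\subset\HH$ of finite volume $|\Omega|$. If $\Lambda$ is a finite union of $\Gamma$-orbits, its \emph{density} is
\[
D(\Lambda)=\frac1{|\Omega|}\sum_{z\in\Gamma\backslash\Lambda}\frac1{\#\Gamma_z},
\]
where $\Gamma_z$ is the stabilizer of $z$. We call $\Lambda$ a \emph{uniqueness set} for $PW_S$ if no non-zero $f\in PW_S$ vanishes on it. For $c\in\ell^2(\Lambda)$, the measure $\sum c_z\delta_z$ has a \emph{spectral gap on $S$} if $\sum f(z)\overline{c_z}=0$ for every $f\in PW_S$ with bounded spectrum.

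\begin{theorem}\label{thm:1}
Let $\Gamma\subset G$ be a lattice, let $\Lambda\subset\HH$ be a finite union of $\Gamma$-orbits, and let $S\subset[0,\infty)$ be a Borel set with $\nu(S)<\infty$.
\begin{enumerate}
\item[$(i)$] $\Lambda$ is a uniqueness set for $PW_S$ if and only if $\nu(S)\leq D(\Lambda)$.
\item[$(ii)$] There is a non-zero $c\in\ell^2(\Lambda)$ such that $\sum c_z\delta_z$ has a spectral gap on $S$ if and only if $\nu(S)<D(\Lambda)$.
\end{enumerate}
\end{theorem}

The lattice may have cusps and torsion. The points need not be generic, and $S$ need not be bounded or regular in any sense. In particular, every orbit is a uniqueness set for all spectra up to the critical measure at once. Both statements are false for $n=1$.

Derivatives may be sampled as well. A \emph{point functional} is a linear combination of derivatives at one point of $\HH$. If $S$ is bounded, a point functional $\eta$ is continuous on $PW_S$, and so $\eta(f)=\langle f,F\rangle$ for a unique $F\in PW_S$. Its translate $f\mapsto\eta(f\circ\gamma)$ is represented by the coherent state $\pi(\gamma)F$. A Bessel family $\{F_\iota\}$ is \emph{$\ell^2$-independent} if $\sum c_\iota F_\iota\neq0$ for every non-zero $c\in\ell^2$.

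\begin{theorem}\label{thm:2}
Let $\Gamma\subset G$ be a torsion-free lattice and let $S\subset[0,\infty)$ be a bounded Borel set. Let $\eta_1,\dots,\eta_N$ be point functionals whose $\Gamma$-translates are linearly independent on $C^\infty(\HH)$, and let $F_1,\dots,F_N\in PW_S$ represent them. Then
\begin{equation}\label{eq:rank}
\dim_\Gamma\overline{\operatorname{span}}\,\{\pi(\gamma)F_i:\gamma\in\Gamma,\ 1\leq i\leq N\}=\min\{N,\ |\Omega|\,\nu(S)\}.
\end{equation}
This system is complete in $PW_S$ if and only if $|\Omega|\nu(S)\leq N$. It is $\ell^2$-independent if and only if $|\Omega|\nu(S)\geq N$.
\end{theorem}

The case $N=1$ is the criterion that Perelomov asked for.

\begin{corollary}\label{cor:perelomov}
Let $\Gamma$ be a torsion-free lattice, let $S$ be bounded with $\nu(S)>0$, and let $F\in PW_S$ represent a non-zero point functional. The coherent states $\{\pi(\gamma)F\}_{\gamma\in\Gamma}$ are complete in $PW_S$ if and only if $|\Omega|\leq1/\nu(S)$. They are $\ell^2$-independent if and only if $|\Omega|\geq1/\nu(S)$.
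\end{corollary}

For the modular group the condition is very explicit.

\begin{corollary}\label{cor:modular}
Let $z$ be a point of the upper half-plane whose stabilizer in $PSL(2,\mathbb Z)$ has order $e_z\in\{1,2,3\}$, and let $\nu(S)<\infty$. The orbit of $z$ is a uniqueness set for $PW_S$ if and only if
\[
\int_S t\tanh(\pi t)\,dt\leq\frac{6}{e_z}.
\]
\end{corollary}

\begin{remark}
These are theorems on completeness, and we do not claim frame bounds. When $\Gamma$ has cusps, $\Lambda$ misses arbitrarily large balls and stable sampling is impossible. We do not know whether, for cocompact $\Gamma$ and bounded $S$, the inequality $\nu(S)<D(\Lambda)$ always implies stable sampling. Our proof needs a continuum of frequencies, so it says nothing about the discrete eigenspaces studied in \cite{AS}.
\end{remark}

\section{Background}

From now on $\Gamma$ is torsion-free, except in Section~\ref{sec:last}. Fix $o\in\HH$ with stabilizer $K$, and normalize Haar measure on $G$ so that it projects to the volume of $\HH$. We give $X=\Gamma\backslash G$ its invariant probability measure $d\xi$. The letter $C$ denotes constants which may change from line to line. They never depend on the point $\xi\in X$ or on the large parameter $M$.

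\subsection{Harmonic analysis along a hyperplane}

Fix a totally geodesic hyperplane $W\cong\HH^{n-1}$ through $o$; it is a line if $n=2$. Let $H\cong SO_0(n-1,1)$ be the identity component of its stabilizer. We write points of $\HH$ as $(x,r)$, where $x$ is the nearest point of $W$ and $r$ is the signed distance. We put
\[
\sigma=\operatorname{sgn}r .
\]
In the hyperboloid model, $(x,r)$ is the vector $(x\cosh r,\sinh r)$. The null vectors $(y,\pm1)$, $y\in W$, represent all boundary points outside $\partial W$. So the boundary is, up to a null set, $B=W\times\{+,-\}$.

In these coordinates Helgason's Plancherel theorem \cite[Chapter III]{Helgason} reads as follows. There is a unitary map $f\mapsto(\widehat f_t)$ from $L^2(\HH)$ onto $L^2(\nu)\otimes L^2(B)$ which turns $\Delta$ into multiplication by $\lambda_t$. If $f$ has bounded spectrum, then
\begin{equation}\label{eq:inversion}
f(x,r)=c_n\sum_\pm\int_0^\infty\!\!\int_W\frac{\widehat f_t(y,\pm)}{(\cosh r\cosh d(x,y)\mp\sinh r)^{\rho+it}}\,dy\,d\nu(t),
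\end{equation}
with $c_n=|\mathbb S^{n-1}|^{-1/2}$. The density of $\nu$ is continuous and positive on $(0,\infty)$, and it has polynomial growth. We identify $L^2(\HH)$ with $L^2(\nu)\otimes L^2(B)$.

The group $G$ acts on $\widehat f_t$ by the spherical principal series $\pi_t$, which is tempered and satisfies $|\pi_t(g)u|=\pi_0(g)|u|$. The subgroup $H$ acts by translations in $y$. The bounded operators commuting with $\pi(G)$ are the multiplications by bounded functions of $t$, and we use the same letter for such a function and its operator. The Plancherel formula on $G$ gives
\begin{equation}\label{eq:plancherel}
\int_G|\langle f,\pi(g)w\rangle|^2dg=\int_0^\infty\|\widehat f_t\|^2\|\widehat w_t\|^2d\nu(t).
\end{equation}

The Laplacian of $W$ has spectrum $\rho_W^2+\omega^2$, $\omega\geq0$, where $\rho_W=\rho-\frac12$. Its Plancherel measure satisfies $\nu_W([0,M])\asymp M^{n-1}$ for $M\geq1$. Let $\Pi_M$ be its spectral projection for $\omega\leq M$, acting in the variable $y$. For fixed $r$ and $t$, the inner integral in \eqref{eq:inversion} is a radial convolution on $W$. Hence $\Pi_M$ is also the corresponding projection in the variable $x$, and it commutes both with $\Delta$ and with $\sigma$. More generally, a \emph{multiplier} is an operator $\int Z(\omega)\otimes d\Pi_\omega$ on $(L^2(\nu)\otimes\mathbb C^2)\otimes L^2(W)$.

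We also recall Rosenblum's formula \cite{Rosenblum}. Let $S$ be compact, let $S'$ be closed and disjoint from $S$, and let $U:PW_S\to PW_{S'}$ be bounded. If $\Delta U-U\Delta=U'$ is bounded, then
\begin{equation}\label{eq:rosenblum}
U=\frac1{2\pi i}\oint(\Delta-\zeta)^{-1}U'(\zeta-\Delta)^{-1}d\zeta .
\end{equation}
The contour winds once around each $\lambda_t$, $t\in S$, and around no $\lambda_t$, $t\in S'$. The resolvents are taken on $PW_{S'}$ and $PW_S$, respectively.

\subsection{Matrix coefficients}

The unit $K$-fixed vector of $\pi_0$ is $e_0(y,\pm)=c_n(\cosh d(o,y))^{-\rho}$. Harish-Chandra's function $\Xi(g)=\langle\pi_0(g)e_0,e_0\rangle$ satisfies $0<\Xi\leq1$ and $\Xi(g)\leq C(1+d)e^{-\rho d}$, where $d=d(o,go)$. Thus $\Xi\in L^s(G)$ for all $s>2$. By the functional equation of spherical functions,
\begin{equation}\label{eq:functional}
\int_G\Xi(g_1gg_2)\,\Xi(g)^s\,dg=\Xi(g_1)\,\Xi(g_2)\int_G\Xi^{1+s}dg .
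\end{equation}

By the Kunze--Stein theorem \cite{Cow78}, for each $s>2$ there is a constant $C_s$ such that
\begin{equation}\label{eq:KS}
\|\langle\varpi(\cdot)u,u'\rangle\|_{L^s(G)}\leq C_s\|u\|\|u'\|
\end{equation}
for every tempered unitary representation $\varpi$ and all vectors $u,u'$. The tensor product of a tempered representation with any unitary representation is tempered.

Let $\kappa(g)a(\xi)=a(\xi g)$ be the representation of $G$ on the space $L^2_0(X)$ of functions with mean zero. For every lattice, $\kappa$ has no almost invariant vectors \cite{Bekka98}. Consequently some tensor power of $\kappa$ is tempered \cite{Cow79}. Applying \eqref{eq:KS} to that power, we get for all large $q<\infty$
\begin{equation}\label{eq:gap}
\|\langle\kappa(\cdot)a,a'\rangle\|_{L^q(G)}\leq C\|a\|\|a'\|,\qquad a,a'\in L_0^2(X).
\end{equation}

\subsection{Two von Neumann algebras}

Let $\cA$ be the commutant of $\pi(\Gamma)$, with its trace $\tau(Y)=\trace(Q_\Omega YQ_\Omega)$, where $Q_\Omega$ is multiplication by the indicator of $\Omega$. The von Neumann dimension $\dim\cV=\dim_\Gamma\cV$ of a closed $\Gamma$-invariant subspace is the trace of its projection. It is faithful and continuous along monotone sequences of finite-dimensional modules. It satisfies the rank--nullity formula for bounded equivariant maps, and $\dim\ell^2(\Gamma)=1$; see \cite[Chapter 1]{Luck}.

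For $\xi=\Gamma g$ and $Y\in\cA$, put
\[
\cV_\xi=\pi(g)^{-1}\cV,\qquad Y(\xi)=\pi(g)^{-1}Y\pi(g),\qquad E(Y)=\int_XY(\xi)\,d\xi .
\]
Since $E(Y)$ commutes with $\pi(G)$, it is a function of $t$. The map $E$ is positive and normal, and $E(vYv')=vE(Y)v'$ for bounded functions $v,v'$ of $t$.

Let $a\in L^\infty(X)$, and let $w,w'\in L^2(\HH)$ be such that $\|\widehat w_t\|$ and $\|\widehat w'_t\|$ are bounded. By \eqref{eq:plancherel},
\[
\mathcal T(a,w,w')f=\int_Ga(\Gamma g)\,\langle f,\pi(g)w'\rangle\,\pi(g)w\,dg
\]
defines an element of $\cA$. The trace of $Y\mathcal T(a,w,w')$ is $\int_Ga(\Gamma g)\langle Q_\Omega Y\pi(g)w,\pi(g)w'\rangle dg$. Summing over the translates of $\Omega$, we obtain
\begin{equation}\label{eq:unfold}
\tau\big(Y\,\mathcal T(a,w,w')\big)=|\Omega|\int_Xa(\xi)\,\langle Y(\xi)w,w'\rangle\,d\xi .
\end{equation}
The choice $a=1$, $w=w'=k_{[0,R]}(\cdot,o)$ gives $\mathcal T=P_{[0,R]}$. Letting $R\to\infty$, we find
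\begin{equation}\label{eq:trace}
\tau(Y)=|\Omega|\int_0^\infty E(Y)\,d\nu\quad(Y\geq0),\qquad\text{and so}\qquad\dim PW_S=|\Omega|\,\nu(S).
\end{equation}

The second algebra measures dimension per unit area of $W$. Fix a torsion-free cocompact lattice $\Gamma_W\subset H$ with fundamental domain $\Omega_W\subset W$. It need not be related to $\Gamma$. Let $\cZ$ be the von Neumann algebra of bounded measurable fields $\xi\mapsto Z(\xi)$ of operators on $L^2(\HH)$ such that
\[
Z(\xi h)=\pi(h)^{-1}Z(\xi)\pi(h),\qquad h\in\Gamma_W .
\]
It contains the fields $Y(\xi)$, $Y\in\cA$, and the multipliers. Let $Q_W$ be multiplication by the indicator of $\{y\in\Omega_W\}$, and put
\[
\Tr Z=\frac1{|\Omega_W|}\int_X\trace\big(Q_WZ(\xi)Q_W\big)\,d\xi .
\]
Summing over the translates of $\Omega_W$ and using the invariance of $d\xi$ shows that $\Tr Z^*Z=\Tr ZZ^*$. So $\Tr$ is a faithful normal trace. For a positive multiplier, $\Tr Z=\int\trace Z(\omega)\,d\nu_W(\omega)$. We use two standard facts about projections $e,d,d_i\in\cZ$.
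\begin{enumerate}
\item[(P1)] For $Z\in\cZ$, the projection onto $(\ker dZ)^\perp$ has trace at most $\Tr d$.
\item[(P2)] If $\Tr e>\sum_i\Tr d_i$, then for $\xi$ in a set of positive measure, $\ran e(\xi)$ contains a unit vector annihilated by all the $d_i(\xi)$.
\end{enumerate}

\section{Proof of the main results}

\subsection{Invariant subspaces fill almost all modes}

If $p$ is the projection onto an invariant subspace, the function $E(p)$ may take arbitrarily small positive values. The first lemma repairs this by a change of weight.

\begin{lemma}\label{lem:balance}
Let $\cV\subset PW_S$ be closed and $\Gamma$-invariant, with $0<\dim\cV<\infty$; here $S$ is any Borel set. There exist $\varepsilon>0$, a Borel function $v:[0,\infty)\to[0,1]$ with $\nu(\{v=1\})>0$, and $Y\in\cA$ such that $T=\{v>0\}$ is contained in $S$ and
\[
0\leq Y\leq P_T,\qquad\ran(v^{1/2}Y)\subset\cV,\qquad E(Y)(t)\geq\varepsilon e^{-t}\quad\text{for a.e. }t\in T .
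\]
\end{lemma}

\begin{proof}
Let $p$ be the projection onto $\cV$ and put $\beta=\int E(p)\,d\nu\in(0,\infty)$. Choose $\varepsilon$ so that $\varepsilon_t=\varepsilon e^{-t}$ satisfies $\int\varepsilon_t\,d\nu\leq\beta/2$. Starting from $v_0=1$, define
\[
Z_j=(p\,v_j^{-1}p)^{-1},\qquad v_{j+1}=\min\Big\{1,\ \max\big\{2^{-j-1},\,E(Z_j)/\varepsilon_t\big\}\Big\}.
\]
The inverse is taken on $\cV$ and extended by zero. The operator $Z_j$ depends monotonically on $v_j$. By induction both sequences decrease, and $Z_j\leq Z_0=p$.

The operator $v_j^{-1/2}Z_jv_j^{-1/2}$ is the orthogonal projection onto $v_j^{-1/2}\cV$, which has the same dimension as $\cV$. Hence, by \eqref{eq:trace},
\[
Z_j\leq v_j,\qquad\int\frac{E(Z_j)}{v_j}\,d\nu=\beta .
\]
Where $v_j<1$ we have $E(Z_j)\leq E(Z_{j-1})\leq\varepsilon_tv_j$. Therefore
\[
\beta\leq\frac\beta2+\int_{\{v_j=1\}}E(p)\,d\nu .
\]
Let $v=\lim v_j$ and $Z=\lim Z_j$. The sets $\{v_j=1\}$ decrease to $\{v=1\}$, which thus has positive measure. Since $E$ is normal, $v=\min\{1,E(Z)/\varepsilon_t\}$. In particular $E(Z)\geq\varepsilon_tv$. As $Z\leq p\leq P_S$, we may take $v=0$ outside $S$.

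Since $0\leq Z\leq v$, there is a unique $Y$ with $0\leq Y\leq P_T$ and $Z=v^{1/2}Yv^{1/2}$. By uniqueness $Y\in\cA$. From $vE(Y)=E(Z)$ we get $E(Y)\geq\varepsilon_t$ on $T$. Finally, $(1-p)v^{1/2}Y$ vanishes on $\ran v^{1/2}$, which is dense in $PW_T$, and it vanishes on $PW_T^\perp$.
\end{proof}

The next lemma says that, on the modes $\omega\leq M$, a $\Gamma$-invariant operator is close to its $G$-average. It is the only place where \eqref{eq:gap} is used. What matters is that the exponent is less than $n$.

\begin{lemma}\label{lem:mixing}
Let $R<\infty$, and let $Y\in\cA$ satisfy $Y=P_{[0,R]}YP_{[0,R]}$. Then $Y^\circ(\xi)=Y(\xi)-E(Y)$ satisfies
\[
\Tr|\Pi_MY^\circ\Pi_M|^2\leq CM^{n-1/2},\qquad M\geq1 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: localization.} For $x\in B$, let $\chi_x$ be the $L^1$-normalized indicator of the ball of radius $\varepsilon_1/M$ about $x$, in the copy of $W$ containing $x$. The averaging operator $\Theta\varphi=\int_B\varphi(x)\chi_x\,dx$ is a contraction on $L^2(B)$, and it is a function of the Laplacian of $W$. The spherical functions of $W$ equal $1$ at the origin and have derivative at most $\rho_W+\omega$. So we can fix $\varepsilon_1\in(0,1)$ such that this function is at least $\frac12$ for $\omega\leq M$. Then
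\begin{equation}\label{eq:HS}
\Tr|\Pi_MY^\circ\Pi_M|^2\leq16\Tr|\Theta Y^\circ\Theta|^2=16\sum_{x_0}\int_X\int_B\|Y^\circ_{x,x_0}(\xi)\|_{HS}^2\,dx\,d\xi .
\end{equation}
Here $x_0$ runs over the two copies of $o$, and the operator $Y^\circ_{x,x_0}(\xi)$ on $L^2([0,R],\nu)$ is defined by
\[
\langle Y^\circ_{x,x_0}(\xi)\alpha,\alpha'\rangle=\langle Y^\circ(\xi)(\alpha\otimes\chi_x),\alpha'\otimes\chi_{x_0}\rangle .
\]
The equality in \eqref{eq:HS} is the formula for a Hilbert--Schmidt norm in terms of a kernel, combined with the $H$-invariance of $d\xi$.

\emph{Step 2: duality.} Fix $x_0$, and consider a finite sum
\[
a(\xi,x,t,t')=\sum_ia_i(\xi)\,\varphi_i(x)\,\alpha_i(t)\,\overline{\alpha_i'(t')}
\]
of products of bounded functions, with $\varphi_i$ compactly supported and $\alpha_i,\alpha_i'$ supported in $[0,R]$. Put $w_i=\alpha_i\otimes\Theta\varphi_i$ and $w_i'=\alpha_i'\otimes\chi_{x_0}$. By Bessel's inequality, it suffices to prove
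\begin{equation}\label{eq:dual}
\Big|\sum_i\int_Xa_i(\xi)\langle Y^\circ(\xi)w_i,w_i'\rangle\,d\xi\Big|^2\leq CM^{n-1/2}\|a\|_2^2 ,
\end{equation}
where the norm is that of $L^2(d\xi\,dx\,d\nu\,d\nu)$. Since $Y^\circ$ has mean zero, we may assume that each $a_i$ has mean zero, and then replace $Y^\circ$ by $Y$. By \eqref{eq:unfold}, the sum in \eqref{eq:dual} equals $\tau(Y\mathcal T)/|\Omega|$, where $\mathcal T=\sum_i\mathcal T(a_i,w_i,w_i')$. As $\tau(Y^*Y)<\infty$, the Cauchy--Schwarz inequality reduces \eqref{eq:dual} to
\begin{equation}\label{eq:TT}
\tau(\mathcal T^*\mathcal T)\leq CM^{n-1/2}\|a\|_2^2 .
\end{equation}

Applying \eqref{eq:unfold} with $\mathcal T^*$ in place of $Y$, we get
\begin{align*}
\frac{\tau(\mathcal T^*\mathcal T)}{|\Omega|}&=\sum_{i,j}\int_G\overline{\langle\kappa(g)a_j,a_i\rangle\langle\pi(g)w_j,w_i\rangle}\;\langle\pi(g)w_j',w_i'\rangle\,dg\\
&=\iint\int_G\overline{\Psi(g)}\,\Phi(g)\,dg\,d\nu(t)\,d\nu(t').
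\end{align*}
Fubini's theorem applies by \eqref{eq:KS} and \eqref{eq:gap}. For fixed $(t,t')$ we have written $a_x=a(\cdot,x,t,t')\in L^2_0(X)$ and
\[
\Phi(g)=\langle\pi_{t'}(g)\chi_{x_0},\chi_{x_0}\rangle,\qquad\Psi(g)=\langle(\kappa\otimes\pi_t)(g)u,u\rangle,\qquad u=\int_Ba_x\otimes\chi_x\,dx .
\]
Put $J=\int_B\|a_x\|^2dx$. Since $\Theta$ is a contraction, $\|u\|^2\leq J$. Inequality \eqref{eq:TT} will follow from
\begin{equation}\label{eq:goal}
\int_G|\Psi\Phi|\,dg\leq CM^{n-1/2}J ,
\end{equation}
with $C$ independent of $t$ and $t'$.

\emph{Step 3: two weighted estimates.} Both $\kappa\otimes\pi_t$ and $\pi_{t'}$ are tempered, and $\|\chi_{x_0}\|^2\leq CM^{n-1}$. We use H\"older's inequality and \eqref{eq:KS} with $s$ close to $2$. For every $\epsilon>0$ this gives
\begin{equation}\label{eq:good}
\int_G|\Psi\Phi|\,\Xi^{\epsilon}\,dg\leq C_\epsilon M^{n-1}J .
\end{equation}

For the second estimate, take $q$ in \eqref{eq:gap} so large that its conjugate exponent $q'>1$ satisfies $(n-1)/q'>n-2$. Take $\theta>0$ with $q'(1-\theta)>1$. For $x\in B$, let $h_x\in H$ carry $o$ to the point of $W$ underlying $x$. Then $\chi_x\leq CM^{n-1}\pi_0(h_x)e_0$ pointwise, and so
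\[
|\langle\pi_t(g)\chi_x,\chi_{x'}\rangle|\leq CM^{2n-2}\,\Xi(h_{x'}^{-1}gh_x),\qquad|\Phi(g)|\leq CM^{2n-2}\,\Xi(g).
\]
By H\"older's inequality, \eqref{eq:gap}, the bound $\Xi^{q'}\leq\Xi$ and \eqref{eq:functional},
\[
\int_G|\langle\kappa(g)a_x,a_{x'}\rangle|\,\Xi(h_{x'}^{-1}gh_x)\,\Xi(g)^{1-\theta}dg\leq C\|a_x\|\|a_{x'}\|\,\Xi(h_x)^{1/q'}\,\Xi(h_{x'})^{1/q'} .
\]
The volume of spheres in $W$ grows like $e^{(n-2)d}$, so $\int_B\Xi(h_x)^{2/q'}dx<\infty$ by the choice of $q$. Integrating in $x$ and $x'$ and using Cauchy--Schwarz, we obtain
\begin{equation}\label{eq:crude}
\int_G|\Psi\Phi|\,\Xi^{-\theta}\,dg\leq CM^{4n-4}J .
\end{equation}
By H\"older's inequality, $\int|\Psi\Phi|$ is at most the geometric mean of \eqref{eq:good} and \eqref{eq:crude} with weights $\theta/(\theta+\epsilon)$ and $\epsilon/(\theta+\epsilon)$. For small $\epsilon$ this gives \eqref{eq:goal}.
\end{proof}

Together the two lemmas let us prescribe almost all low modes of a function in $\cV$.

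\begin{proposition}\label{prop:fill}
Let $\cV\subset PW_S$ be as in Lemma~\ref{lem:balance}. There is a compact set $T'\subset S\setminus\{0\}$ of positive measure with the following property. For every $R\geq\max T'$ there is a constant $C$, and for every $M\geq1$ there is a projection $d\in\cZ$ with
\[
\Tr d\leq CM^{n-1/2},
\]
such that for a.e. $\xi$, every $u\in\Pi_MPW_{T'}$ with $d(\xi)u=0$ has the form
\[
u=\Pi_MP_{[0,R]}f,\qquad f\in\cV_\xi,\qquad\|f\|\leq C\|u\| .
\]
\end{proposition}

\begin{proof}
Take $\varepsilon,v,T,Y$ from Lemma~\ref{lem:balance}, and let $T'\subset\{v=1\}\setminus\{0\}$ be compact and of positive measure. Put
\[
e=\Pi_MP_{T\cap[0,R]},\qquad\varepsilon'=\tfrac12\varepsilon e^{-R},\qquad Y_1(\xi)=e\,(Y(\xi)-E(Y))\,e .
\]
Let $d'$ be the spectral projection of $|Y_1|$ for $(\varepsilon',\infty)$. Lemma~\ref{lem:mixing}, applied to $P_{[0,R]}YP_{[0,R]}$, and Chebyshev's inequality give $\Tr d'\leq CM^{n-1/2}$.

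The self-adjoint field $E(Y)e+Y_1(1-d')$ is at least $\varepsilon'$ on $\ran e$. Let $Z\in\cZ$ be its inverse there, extended by zero. Then $\|Z\|\leq1/\varepsilon'$ and
\[
e\,Y(\xi)Z(\xi)=e+Y_1(\xi)d'(\xi)Z(\xi).
\]
Let $d$ be the projection onto $(\ker d'Z)^\perp$. By (P1), $\Tr d\leq\Tr d'$. Given $u$ as in the statement, put $f=v^{1/2}Y(\xi)Z(\xi)u$. Then $f\in\cV_\xi$ and $\|f\|\leq\|u\|/\varepsilon'$. Moreover,
\[
\Pi_MP_{[0,R]}f=v^{1/2}e\,Y(\xi)Z(\xi)u=v^{1/2}u=u ,
\]
since $v=1$ on $T'$.
\end{proof}

\subsection{The flux through a hyperplane}

Write $\widehat f_t^{\,\mathrm{ev}}$ and $\widehat f_t^{\,\mathrm{odd}}$ for $2^{-1/2}\big(\widehat f_t(\cdot,+)\pm\widehat f_t(\cdot,-)\big)$. They correspond to the parts of $f$ which are even and odd in $r$. Let $P^{\mathrm{ev}}$ be the projection onto the even functions.

\begin{lemma}\label{lem:modes}
For every $R_0<\infty$ there are $c_0,C>0$ such that the following hold for $f\in PW_{[0,R_0]}$.
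\begin{enumerate}
\item[$(i)$] If $\Pi_Mf=0$, then $\|f\|_{L^2(\{|r|<3\})}\leq Ce^{-c_0M}\|f\|$.
\item[$(ii)$] The Cauchy data of $f$ on $W$ are
\[
f|_W=\int b_0(t,\omega)\widehat f_t^{\,\mathrm{ev}}d\nu(t),\qquad\partial_rf|_W=\int b_1(t,\omega)\widehat f_t^{\,\mathrm{odd}}d\nu(t).
\]
Here $b_0,b_1$ are continuous functions acting through the Laplacian of $W$, and $e^{-C(1+\omega)}\leq|b_j(t,\omega)|\leq C$ for $t\leq R_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use upper half-space coordinates $(\zeta,e^u)$, $\zeta\in\R^{n-2}$, on $W$. Then $\cosh d(o,\cdot)=\cosh u+\frac12e^{-u}|\zeta|^2$, and the volume is $e^{-2\rho_Wu}d\zeta\,du$. Let $|\vartheta|<1$ and $\operatorname{Re}s>\rho_W$. Integrate $(\cosh d-\vartheta)^{-s}$ against the eigenfunction $e^{(\rho_W+i\omega)u}$, first in $\zeta$. This shows that convolution with this kernel is the function
\begin{equation}\label{eq:abel}
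\mathfrak c(s)\int_\R(\cosh u-\vartheta)^{\rho_W-s}e^{i\omega u}du,\qquad\mathfrak c(s)=\int_{\R^{n-2}}\big(1+\tfrac12|\zeta|^2\big)^{-s}d\zeta,
\end{equation}
of the Laplacian of $W$. The factor $\mathfrak c(s)$ is continuous and has no zeros: it is a multiple of a beta integral, and it equals $1$ if $n=2$.

In \eqref{eq:inversion} we have $s=\rho+it$ and $\vartheta=\pm\tanh r$, so that $\rho_W-s=-\frac12-it$. Choose $c_0\in(0,1)$ with $\cos c_0>\tanh3$. For $|r|<3$ we may move the contour in \eqref{eq:abel} to $\R+ic_0$, which bounds it by $Ce^{-c_0\omega}$. Since $\nu([0,R_0])<\infty$, this proves $(i)$.

At $r=0$, the kernel in \eqref{eq:inversion} is $(\cosh d)^{-s}$, and its $r$-derivative is $\pm s(\cosh d)^{-s-1}$. Now $(ii)$ follows from \eqref{eq:abel}, Stirling's formula and Euler's integral
\[
\int_\R(\cosh u)^{-w}e^{i\omega u}du=2^{w-1}\mathrm B\Big(\frac{w+i\omega}2,\frac{w-i\omega}2\Big),
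\]
with $w=\frac12+it$ and $w=\frac32+it$.
\end{proof}

Multiplication by $\sigma$ couples any two sets of frequencies, in many independent ways.

\begin{lemma}\label{lem:cauchy}
Let $T_0,T_1\subset(0,\infty)$ be disjoint compact sets of positive measure, let $m\geq0$, and put
\[
L=P_{T_1}\,\sigma\,\Delta^mP_{T_0}P^{\mathrm{ev}} .
\]
Then $L$ is a multiplier. For every $c>0$ there is $c_1>0$ such that, for all large $M$, the spectral projection $e_M$ of $|L|\Pi_M$ for $[e^{-cM},\infty)$ satisfies $\Tr e_M\geq c_1M^n$.
\end{lemma}

\begin{proof}
Let $f\in PW_{T_0}$ be even and let $g\in PW_{T_1}$. Green's formula on the two half-spaces gives
\[
\langle\sigma f,\Delta g\rangle-\langle\sigma\Delta f,g\rangle=2\int_Wf\,\overline{\partial_rg}\,dx .
\]
By \eqref{eq:rosenblum} and Lemma~\ref{lem:modes}$(ii)$, $L$ is a multiplier from even to odd functions, and $L(\omega):L^2(T_0,\nu)\to L^2(T_1,\nu)$ has kernel
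\[
\frac{2\lambda_t^m\,b_0(t,\omega)\,\overline{b_1(t',\omega)}}{\lambda_{t'}-\lambda_t},\qquad t\in T_0,\quad t'\in T_1 .
\]
Let $I,I'\subset\R$ be the images of $T_0,T_1$ under $t\mapsto\lambda_t$. Let $\mathcal K:L^2(I)\to L^2(I')$ have kernel $1/(y-x)$. On $T_0\cup T_1$ the density $d\nu/d\lambda$ is bounded above and below. So the singular values satisfy $s_j(L(\omega))\geq e^{-C(1+\omega)}s_j(\mathcal K)$. We claim that
\begin{equation}\label{eq:sj}
s_j(\mathcal K)\geq e^{-Cj},\qquad j\geq1 .
\end{equation}

Cut $I$ into $2j$ consecutive pieces of equal measure and keep every second one. Call them $I_1,\dots,I_j$, and define $I_1',\dots,I_j'$ in the same way. Choose any $x_a\in I_a$ and $y_b\in I'_b$. Then $|x_a-x_l|\geq|a-l|/(Cj)$, and likewise for the $y_b$. By Cauchy's formula, the entries of the inverse of the matrix $\big(1/(y_b-x_a)\big)$ have moduli
\[
\frac{\prod_l|y_l-x_a|\ \prod_l|y_b-x_l|}{|y_b-x_a|\ \prod_{l\neq a}|x_a-x_l|\ \prod_{l\neq b}|y_b-y_l|}\leq e^{Cj}.
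\]
Here we used $(a-1)!\,(j-a)!\geq2^{1-j}(j-1)!$. If $\mathcal F$ is a kernel of rank less than $j$, the matrix $(\mathcal F(x_a,y_b))$ is singular. Hence
\[
\sum_{a,b}\Big|\frac1{y_b-x_a}-\mathcal F(x_a,y_b)\Big|^2\geq e^{-Cj}.
\]
Averaging over the choice of the points gives $\|\mathcal K-\mathcal F\|_{HS}^2\geq e^{-Cj}$ for all such $\mathcal F$. That is, $\sum_{i\geq j}s_i(\mathcal K)^2\geq e^{-Cj}$. By Cauchy's integral formula, $\mathcal K$ is an integral of rank-one operators over a contour, so it is of trace class. Since $\sum_{i\geq j}s_i^2\leq s_j\sum_is_i$, this proves \eqref{eq:sj}.

Thus $s_j(L(\omega))\geq e^{-C(j+\omega)}$. Choose $\beta\in(0,1)$ with $2C\beta<c$. For large $M$ and $\omega\leq\beta M$, the operator $L(\omega)$ has at least $\beta M$ singular values above $e^{-cM}$. Therefore $\Tr e_M\geq\beta M\,\nu_W([0,\beta M])\geq c_1M^n$.
\end{proof}

\subsection{Kernel and cokernel}

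We now take up the setting of Theorem~\ref{thm:2}. Write $\eta_\iota$, $\iota\in\mathcal I=\Gamma\times\{1,\dots,N\}$, for the translated functionals, and $z_\iota$ for their supports. Fix an integer $m$ such that $2m-n/2$ exceeds the orders of the $\eta_i$. The points $z_\iota$ form finitely many uniformly separated orbits. By the Sobolev embedding and interior elliptic estimates, the operator
\[
A:L^2(\HH)\to\ell^2(\mathcal I),\qquad Af=\big(\eta_\iota(\Delta^{-m}f)\big)_{\iota\in\mathcal I},
\]
is bounded. By linear independence there are $\varphi_1,\dots,\varphi_N\in C_c^\infty(\HH)$ whose translates are biorthogonal to the $\eta_\iota$, so $A$ is onto. Hence $A^*$ is bounded below. For $w$ in the domain of $\Delta^m$ and $c\in\ell^2(\mathcal I)$,
\begin{equation}\label{eq:pairing}
\sum_\iota\eta_\iota(w)\overline{c_\iota}=\langle\Delta^mw,A^*c\rangle .
\end{equation}

For bounded $S$, put
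\[
\cM^S=\{f\in PW_S:\eta_\iota(f)=0\text{ for all }\iota\},\qquad\cN^S=\ran A^*\cap PW_S^\perp .
\]
The bounded equivariant map $f\mapsto(\eta_\iota(f))$ from $PW_S$ to $\ell^2(\mathcal I)$ has kernel $\cM^S$. The operator $A^*$ maps the orthogonal complement of its range isomorphically onto $\cN^S$. By \eqref{eq:trace} and rank--nullity,
\begin{equation}\label{eq:index}
\dim\cM^S-\dim\cN^S=|\Omega|\,\nu(S)-N .
\end{equation}

The next lemma expresses that the flux vanishes between kernel and cokernel. It is arranged so that the unbounded spectrum of $\cN^S$ contributes only an error term.

\begin{lemma}\label{lem:flux}
Let $S_0\subset S_1\subset[0,\infty)$, with $S_0$ compact and $S_1$ bounded and relatively open. Let $R_0=\max S_0$, take $c_0$ from Lemma~\ref{lem:modes}, and let $R>R_0$. There is a constant $C$ such that the following holds for a.e. $\xi$ and all $M\geq1$ and $k\geq m$. Let $f\in\cM^{S_0}_\xi$ and $\psi\in\cN^{S_1}_\xi$, and suppose that $u=\Pi_Mf$ satisfies
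\begin{equation}\label{eq:jets}
\Delta^ju=\partial_r\Delta^ju=0\quad\text{on }W,\qquad0\leq j<k .
\end{equation}
Then
\[
|\langle\sigma\Delta^mu,P_{[0,R]}\psi\rangle|\leq C\Big(e^{-c_0M}+\big(\lambda_{R_0}/\lambda_R\big)^k\Big)\|f\|\|\psi\| .
\]
\end{lemma}

\begin{proof}
For $\xi=\Gamma g$, move the functionals by $g^{-1}$ and keep the notation $\eta_\iota$, $z_\iota$, $A$. This does not affect any of the constants. For a.e. $\xi$ no $z_\iota$ lies on $W$. Write $\psi=A^*c$, so that $\|c\|\leq C\|\psi\|$, and put $f'=f-u$. Since every $\eta_\iota(f)$ is zero,
\begin{equation}\label{eq:zero}
\sum_\iota\sigma(z_\iota)\eta_\iota(u)\overline{c_\iota}=-\sum_\iota\sigma(z_\iota)\eta_\iota(f')\overline{c_\iota}.
\end{equation}

By \eqref{eq:jets}, $\Delta^j(\sigma u)=\sigma\Delta^ju$ as distributions for $j\leq k$. So $\sigma u$ lies in the domain of $\Delta^k$. By \eqref{eq:pairing}, the left side of \eqref{eq:zero} is $\langle\sigma\Delta^mu,\psi\rangle$. Moreover,
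\[
\|P_{(R,\infty)}\sigma\Delta^mu\|\leq\lambda_R^{m-k}\|\sigma\Delta^ku\|\leq\lambda_R^m\big(\lambda_{R_0}/\lambda_R\big)^k\|f\| .
\]
It remains to bound the right side of \eqref{eq:zero} by $Ce^{-c_0M}\|f\|\|\psi\|$.

Lemma~\ref{lem:modes}$(i)$ applies to all powers of $\Delta$ acting on a function $w\in PW_{S_0}$ with $\Pi_Mw=0$. By interior elliptic estimates, such a $w$ satisfies
\begin{equation}\label{eq:slab}
\|w\|_{H^{2m}(\{|r|<2\})}\leq Ce^{-c_0M}\|w\| .
\end{equation}
Let $h$ be a smooth function of $r$ which equals $\sigma$ for $|r|\geq\frac12$. All its covariant derivatives are bounded. The numbers $\sigma(z_\iota)\eta_\iota(f')-\eta_\iota(hf')$ vanish unless $z_\iota$ lies in $\{|r|\leq1\}$. By \eqref{eq:slab}, their $\ell^2$-norm is at most $Ce^{-c_0M}\|f\|$. Up to an admissible error and a sign, the right side of \eqref{eq:zero} is therefore
\[
\langle\Delta^m(hf'),\psi\rangle=\langle[\Delta^m,h]f',\psi\rangle+\langle h\Delta^mf',\psi\rangle .
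\]
The commutator is a differential operator of order less than $2m$, with bounded coefficients supported in $\{|r|\leq1\}$. So \eqref{eq:slab} bounds the first term.

For the second term, recall that $\psi\in PW_{S'}$, where $S'=[0,\infty)\setminus S_1$ is closed and disjoint from $S_0$. Put $U=P_{S'}\,h\,P_{S_0}(1-\Pi_M)$. Then
\[
\Delta U-U\Delta=P_{S'}[\Delta,h]P_{S_0}(1-\Pi_M)
\]
has norm at most $Ce^{-c_0M}$, again by \eqref{eq:slab}. By \eqref{eq:rosenblum}, $\|U\|\leq Ce^{-c_0M}$. The second term is $\langle U\Delta^mf',\psi\rangle$, so the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:2}}

We show that $\cM^S$ and $\cN^S$ cannot both be non-zero. Suppose they are. For $S_0\subset S\subset S_1$ we have $\cM^{S_0}=\cM^S\cap PW_{S\setminus S_0}^\perp$ and $\cN^{S_1}=\cN^S\cap PW_{S_1\setminus S}^\perp$. Hence
\[
\dim\cM^{S_0}\geq\dim\cM^S-|\Omega|\nu(S\setminus S_0),\qquad\dim\cN^{S_1}\geq\dim\cN^S-|\Omega|\nu(S_1\setminus S).
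\]
Since $\nu$ is regular, we can choose $S_0$ compact and $S_1$ bounded and relatively open so that both dimensions are positive. Both are finite.

The parameters are now chosen in the following order. Let $R_0$ and $c_0$ be as in Lemma~\ref{lem:flux}. Proposition~\ref{prop:fill}, applied to $\cM^{S_0}$ and to $\cN^{S_1}$, gives compact sets
\[
T_0\subset S_0,\qquad T_1\subset[0,\infty)\setminus S_1 ,
\]
which have positive measure and do not contain $0$. Let $L$, $e_M$ and $c_1$ be given by Lemma~\ref{lem:cauchy} with $c=c_0/2$. Choose $\delta>0$ so small that $k=\lceil\delta M\rceil$ satisfies
\[
k\,\nu_W([0,M])\leq\tfrac12c_1M^n\qquad\text{for large }M .
\]
Then choose $R>\max(S_0\cup T_1)$ so large that $(\lambda_{R_0}/\lambda_R)^\delta\leq e^{-c_0}$. Finally, let $M$ be large.

For these $R$ and $M$, let $d_0$ and $d_1$ be the projections which Proposition~\ref{prop:fill} associates with $\cM^{S_0}$ and $\cN^{S_1}$. Let $d_1'$ be the projection onto $(\ker d_1L)^\perp$. By (P1),
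\[
\Tr d_0+\Tr d_1'\leq CM^{n-1/2}.
\]
Let $d_2$ be the following multiplier on even functions. For $\omega\leq M$, $d_2(\omega)$ is the projection onto the span in $L^2(T_0,\nu)$ of the functions $\lambda_t^j\,\overline{b_0(t,\omega)}$, $0\leq j<k$. For $\omega>M$ it is zero. Then $\Tr d_2\leq\frac12c_1M^n$. By Lemma~\ref{lem:modes}$(ii)$, an even $u\in\Pi_MPW_{T_0}$ with $d_2u=0$ satisfies \eqref{eq:jets}.

For large $M$ we have
\[
\Tr d_0+\Tr d_1'+\Tr d_2<c_1M^n\leq\Tr e_M .
\]
By (P2), there are a point $\xi$, outside the exceptional null sets above, and an even unit vector $u\in\Pi_MPW_{T_0}$ which satisfies \eqref{eq:jets} and
\begin{equation}\label{eq:large}
d_0(\xi)u=0,\qquad d_1(\xi)Lu=0,\qquad\|Lu\|\geq e^{-c_0M/2}.
\end{equation}
Note that $Lu\in\Pi_MPW_{T_1}$. Proposition~\ref{prop:fill} yields $f\in\cM^{S_0}_\xi$ and $\psi\in\cN^{S_1}_\xi$ with
\[
\Pi_Mf=u,\qquad\|f\|\leq C,\qquad\Pi_MP_{[0,R]}\psi=Lu,\qquad\|\psi\|\leq C\|Lu\| .
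\]
Since $\Pi_M$ commutes with $\sigma$ and $\Delta$,
\[
\langle\sigma\Delta^mu,P_{[0,R]}\psi\rangle=\langle\sigma\Delta^mu,Lu\rangle=\|Lu\|^2 .
\]
By Lemma~\ref{lem:flux} and the choice of $R$, the left side is at most $Ce^{-c_0M}\|Lu\|$ in modulus. Hence $\|Lu\|\leq Ce^{-c_0M}$. This contradicts \eqref{eq:large} for large $M$.

So one of the two spaces is zero, and \eqref{eq:index} gives
\begin{equation}\label{eq:final}
\dim\cM^S=\big(|\Omega|\nu(S)-N\big)_+,\qquad\dim\cN^S=\big(N-|\Omega|\nu(S)\big)_+ .
\end{equation}
The closed span in \eqref{eq:rank} is $PW_S\ominus\cM^S$. The space of $\ell^2$-relations among the vectors $\pi(\gamma)F_i$ is isomorphic to $\cN^S$. All the assertions follow. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:1} and the corollaries}\label{sec:last}

By Selberg's lemma, $\Gamma$ has a torsion-free subgroup $\Gamma'$ of finite index. An orbit $\Gamma z$ splits into $[\Gamma:\Gamma']/\#\Gamma_z$ orbits of $\Gamma'$, so the density is unchanged on passing to $\Gamma'$. We may thus assume that $\Gamma$ is torsion-free and that $\Lambda$ consists of $N=|\Omega|D(\Lambda)$ orbits. Let the $\eta_i$ be the evaluations at representatives of these orbits. For bounded $S$, both assertions are contained in \eqref{eq:final}.

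If $S$ is unbounded and $\nu(S)<\infty$, the same definitions of $\cM^S$ and $\cN^S$ make sense. With $S_R=S\cap[0,R]$,
\[
\dim\cM^{S_R}\leq\dim\cM^S\leq\dim\cM^{S_R}+|\Omega|\nu(S\setminus S_R),\qquad\cN^S=\bigcap_R\cN^{S_R}.
\]
Letting $R\to\infty$ shows that \eqref{eq:final} still holds. Now $\Lambda$ is a uniqueness set exactly when $\cM^S=0$. By \eqref{eq:pairing}, the measure $\sum c_z\delta_z$ has a spectral gap on $S$ exactly when $A^*c\in\cN^S$. This proves Theorem~\ref{thm:1}.

Corollary~\ref{cor:perelomov} is the case $N=1$ of Theorem~\ref{thm:2}; the translates of the functional are independent because their supports are distinct. Corollary~\ref{cor:modular} follows from Theorem~\ref{thm:1}, since $|\Omega|=\pi/3$ and the orbit has density $3/(\pi e_z)$. \hfill$\Box$

\end{document}
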